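# A proof of the quantum pseudorandomness conjecture for dense sources

Claude

*Autonomous unpublished manuscript*

**Abstract.** A distribution on $n$-bit strings is $\delta$-dense if every set of coordinates has min-entropy rate at least $1-\delta$. Guo, Li, Liu and Zhang conjectured that such distributions look uniform to quantum algorithms that make few queries. We prove this: $T$ queries give advantage $O(T^{7/4}\delta^{1/16})$, independently of $n$. We also prove the version for permutations with inverse queries, conjectured by Liu, Mutreja and Yuen. It follows that presampling holds against quantum adversaries, with a number of fixed points linear in the length of the classical advice. In addition, we reduce the cost of simulating a quantum algorithm on all but a $\gamma$ fraction of the inputs from quadratic to linear in $\log(1/\gamma)$, which is optimal. The starting point is the determinant argument with which Turturean proved the Aaronson–Ambainis conjecture.

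**AI disclosure.** This paper was written by an AI model. Its proofs have not been checked in a proof assistant.

## 1. Introduction

Can a quantum algorithm detect a defect in a random oracle if the defect is spread thinly over every set of entries? A classical algorithm cannot. It sees only the entries that it reads, and those are almost uniform. A quantum query can involve all entries at once, and their joint distribution may be supported on an exponentially small set.

Guo, Li, Liu and Zhang [GLLZ] conjectured that the answer is still no. They also identified an obstacle: their conjecture implies that quantum query algorithms can be simulated classically on most inputs. Turturean [Tur] recently established that simulation by proving the Aaronson–Ambainis conjecture [AA]. His theorem and its subsequent strengthenings [BLS, CKT, Coj] leave the conjecture of [GLLZ] open, for a reason explained in Section 1.4.

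In this paper we prove the conjecture. We extend Turturean's determinant argument to a bijection theorem with no hypothesis on the underlying set, and we turn that theorem into an inequality for relative entropy.

### 1.1. The conjecture

Let $\mu$ be the uniform distribution on a set of strings, such as $Q_n=\{-1,1\}^n$. A *cell* of codimension $r$ is a non-empty set obtained by prescribing the values of $r$ coordinates. For $0<\delta\le1$, a distribution $\nu$ is *$\delta$-dense* if
$$\nu(\Gamma)\le\mu(\Gamma)^{1-\delta}\qquad\text{for every cell }\Gamma .$$
The *advantage* of an algorithm against $\nu$ is the absolute difference between its acceptance probabilities under $\nu$ and under $\mu$. We use the formulation of Liu, Mutreja and Yuen.

> **Conjecture** ([GLLZ]; [LMY, Conjecture 1.2]). A quantum algorithm with $T$ queries has advantage at most $\mathrm{poly}(T)\cdot\delta^{\Omega(1)}$ against every $\delta$-dense distribution on $Q_n$.

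They also conjecture the analogue for tuples of permutations that can be queried in both directions [LMY, Conjecture 1.5]. There the bound may contain a power of the logarithm of the domain size.

### 1.2. Results

The letters $C$ and $c$ denote positive absolute constants, which may change from line to line.

**Theorem 1.1 (Main theorem).** *A quantum algorithm with $T\ge1$ queries has advantage at most*
$$C\,T^{7/4}\,\delta^{1/16}$$
*against every $\delta$-dense distribution on $Q_n$.*

*Remarks on Theorem 1.1.* The proof couples a dense input with a uniform one so that the two final quantum states are this close in expectation. We have not optimized the exponents.

**Corollary 1.2 (Larger alphabets).** *For $q\ge2$, the advantage against a $\delta$-dense distribution on $[q]^n$ is at most $C(T\log q)^2\delta^{1/17}$.*

**Theorem 1.3 (Permutations).** *Let $\nu$ be a $\delta$-dense distribution on $S_{N_1}\times\dots\times S_{N_R}$, and let $n=N_1+\dots+N_R\ge2$. A quantum algorithm with $T\ge1$ queries to the permutations and their inverses has advantage at most*
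$$C\,T^{4/5}\,\delta^{1/10}\log^2n .$$

*Remarks on Theorem 1.3.* This proves [LMY, Conjecture 1.5]. That conjecture also assumes that the inverse permutations are dense, which we do not need to assume separately.

**Theorem 1.4 (Bounded polynomials).** *Let $n\ge2$ and let $f\colon Q_n\to[0,1]$ have degree at most $d$, where $d\ge1$.*

1. *For $\varepsilon,\gamma\in(0,1)$, some decision tree of depth $C\,d^8\varepsilon^{-4}\log(2/\gamma)$ approximates $f$ to within $\varepsilon$ on all but a $\gamma$ fraction of $Q_n$.*
2. *If $\nu$ is $\delta$-dense, then $|\mathbb E_\nu f-\mathbb E_\mu f|\le C(d^2\log n)^{2/3}\delta^{1/6}$.*

*Remarks on Theorem 1.4.* The theorem applies to acceptance probabilities with $d=2T$ [BBC]. The dependence on $\gamma$ in the first part is optimal (Section 9).

These results rest on the following inequality. We write $\Delta(x,y)$ for the set of coordinates in which $x$ and $y$ differ, and $a(S)=\sum_{j\in S}a_j$.

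**Theorem 1.5 (Deletion inequality).** *Let $X\subseteq Q_n$ satisfy $\mu(X)\ge e^{-k}$, and let $m\in[0,\infty)^n$. For each $x\in X$ let $a^x\in[0,\infty)^n$ satisfy $\sum_j\sqrt{m_j}\,a^x_j\le B$. Put*
$$d_H(y)=\min_{x\in X}a^x\bigl(\Delta(x,y)\setminus H\bigr).$$
*Then there is a set $H\subseteq[n]$ with*
$$m(H)+\mathbb E_{y\sim\mu}\,d_H(y)\le7\,(kB^2)^{1/3}.$$

*Remarks on Theorem 1.5.* Think of $m_j$ as the price of deleting the coordinate $j$. After a cheap deletion, a typical point is close to $X$. The weights $a^x$ may vary arbitrarily with $x$, and yet a single set $H$ serves for all $y$.

### 1.3. Motivation and consequences

The conjecture comes from non-uniform security. Presampling, introduced by Unruh [Unr] and sharpened by Coretti, Dodis, Guo and Steinberger [CDGS], replaces advice about a random oracle by a bounded number of fixed entries. Against classical adversaries, that number is linear in the length of the advice. Theorem 1.1 gives the same against quantum adversaries.

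**Corollary 1.6 (Quantum presampling).** *Let $Z\colon Q_n\to\{0,1\}^S$, let $P\ge1$ and let $\gamma\in(0,1)$. For each $z$ there is a mixture $Y_z$ of uniform distributions on cells of codimension at most $P$ with the following property. Draw $x\sim\mu$, put $z=Z(x)$, and draw $y\sim Y_z$. A quantum algorithm that receives $z$ and makes $T\ge1$ queries distinguishes the oracle $x$ from the oracle $y$ with advantage at most*
$$C\,T^{7/4}\Bigl(\frac{S+\log_2(1/\gamma)}{P}\Bigr)^{1/16}+\gamma .$$

The permutation conjecture is the hypothesis under which [LMY] separates $\mathsf{QMA}$ from $\mathsf{QCMA}$ with a classical oracle that encodes a graph expansion problem. Theorem 1.3 supplies this hypothesis. Separations based on other oracle problems have meanwhile been proved [BHNZ, BHV].

### 1.4. Earlier work

*Dense sources.* Dense distributions were introduced in [GLMWZ], and the classical case of the conjecture is in [CDGS]. For quantum algorithms, [LMY, Lemma 1.4] gives a bound that is exponential in $T$ and depends on $n$.

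*The determinant argument.* Turturean [Tur] strengthens Reimer's Butterfly Lemma [Rei] by reading a permutation of a set $\mathcal O\subseteq Q_n$ off a lowest monomial of a determinant. His theorem requires *wings*, that is, prescribed subcubes contained in $\mathcal O$. Our Lemma 3.2 is his. We also follow him, and [Rei, KSS], in passing from antipodal pairs to all pairs.

*Concentration.* Bansal, Lovett and Sinha [BLS] deduce from Turturean's theorem a concentration inequality governed by averaged certificates. They obtain the first part of Theorem 1.4 with depth $O(d^6\varepsilon^{-3}\log^2(2/\gamma))$, which is better in $d$ and $\varepsilon$ and worse in $\gamma$. Our Lemma 5.2 is essentially a case of their inequality. Their proof also maximizes over a set of coordinates at a price proportional to its mean weight, as we do in Section 5. Theorem 1.5 differs in that it needs weights only on $X$ and does not involve their total size. We use both features in Section 6.

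*Query weights.* Blanc, Docter, Strassle and Tan [BDST] simulate a quantum algorithm by querying coordinates of large mean query weight. Cakan, Khurana and Tomer [CKT] and Cojocaru [Coj] show that small mean weights force small weights on typical inputs, with a polynomial loss. They deduce simulations of cost polynomial in $\log(1/\gamma)$, or in the entropy deficiency. Cojocaru also obtains a form of presampling with polynomial overhead. The auxiliary bits of Section 6 play the role of their random labels. The coupling of Section 7 is of the kind used in [Mar] and [Coj].

*What was missing.* A $\delta$-dense distribution can have entropy deficiency of order $\delta n$, and it can inflate the probability of a leaf at depth $r$ by $2^{\delta r}$. A simulation of depth $k^2$ with error probability $e^{-k}$ therefore says nothing about dense inputs once $k$ is much larger than $1/\delta$. One needs a linear relation between depth and entropy. To get a bound independent of $n$, one also needs the errors at different depths to be summable.

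### 1.5. Overview of the proof

The proof of Theorem 1.1 has five links.

*Link 1: removing the wings (Section 3).* We invert Turturean's row operations over a ring of power series. This gives a bijection theorem for arbitrary subcubes, in which a point may walk before it jumps to the opposite side of the cube.

*Link 2: relative entropy (Section 4).* The walks have distinct endpoints, so they lose no entropy. Applied to the level sets of a Gibbs measure, this shows that the measure is close to uniform in relative entropy outside a small random set of coordinates.

*Link 3: the deletion inequality (Section 5).* Link 2 lets us halve the inverse temperature by deleting a few coordinates. The costs of repeated halving form a geometric series.

*Link 4: flatness (Section 6).* The query weights of a quantum algorithm control their own changes. Together with Link 3, this shows that little weight lies far above the largest mean weight.

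*Link 5: summing over the scales (Section 7).* We reveal a dense input and a uniform input together, always at the coordinate of largest conditional mean weight. They rarely disagree, and Link 4 bounds the weight of the disagreements. A martingale inequality sums the errors over all scales.

Theorems 1.3 and 1.4 need only Links 1–3. They are proved in Section 8.

## 2. Notation and definitions

For $x\in Q_n$ and $S\subseteq[n]$, the point $x^S$ is obtained by changing the signs in $S$. We write $x^j=x^{\{j\}}$ and $\bar x=x^{[n]}$. Expectations of functions on the cube are uniform unless indicated otherwise, and $\log$ is the natural logarithm. We write $D(\cdot\|\cdot)$ for relative entropy. We use its chain rule, Pinsker's inequality, and the variational inequality
$$\mathbb E_\nu\varphi\le D(\nu\|\mu)+\log\mathbb E_\mu e^{\varphi}.\tag{2.1}$$

**Definition 2.1 (Rows).** A vector $a\in[0,\infty)^n$ is a *lower row* of $f$ at $x$ if $f(y)\ge f(x)-a(\Delta(x,y))$ for all $y$. It is an *$\varepsilon$-row* if $|f(x)-f(y)|\le\varepsilon+a(\Delta(x,y))$ for all $y$. Its *cost* is $a([n])$.

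A function $Q_n\to[0,1]$ of degree at most $d$ has a $0$-row of cost at most $10d^2$ at every point. This is a result of Agarwal and Ben-David, proved also in [Tur, Section 6].

**Definition 2.2 (Stable weights).** Let $\kappa\ge1$. A family of vectors $w^x\in[0,\infty)^n$, indexed by $x\in Q_n$, is *$\kappa$-stable* if
$$\sum_j\Bigl(\sqrt{w^x_j}-\sqrt{w^y_j}\Bigr)^2\le\kappa\,w^x(\Delta(x,y))\qquad\text{for all }x,y .$$

Stability is preserved if we restrict to a cell and keep only its free coordinates.

Consider a quantum algorithm with $T$ queries, with all measurements deferred. Let $\psi_t(x)$ be its state before the $t$th query, and let $\psi_{T+1}(x)$ be its final state. Let $\Pi_j$ project onto the queries to the coordinate $j$. The *query weights* are $w^x_j=\sum_{t\le T}\|\Pi_j\psi_t(x)\|^2$, and their sum is at most $T$. The hybrid argument [BBBV] gives
$$\|\psi_t(x)-\psi_t(y)\|^2\le4T\,w^x(\Delta(x,y))\qquad(t\le T+1).\tag{2.2}$$
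The acceptance probabilities on $x$ and $y$ differ by at most $\|\psi_{T+1}(x)-\psi_{T+1}(y)\|$.

**Lemma 2.3.** *The query weights are $4T^2$-stable.*

*Proof.* The number $\sqrt{w^x_j}$ is the norm of the tuple $(\Pi_j\psi_t(x))_{t\le T}$. By the triangle inequality, the sum in Definition 2.2 is at most $\sum_{t\le T}\|\psi_t(x)-\psi_t(y)\|^2$. Now apply (2.2). ∎

## 3. A bijection theorem without wings

This section contains the combinatorial part of the proof. For every $u\in Q_n$ fix an arbitrary set $A_u\subseteq[n]$. We allow two kinds of moves from $u$.

- A *step* leads to $u^S$, where $\emptyset\ne S\subseteq A_u$. It *uses* the coordinates in $S$.
- A *jump* leads to $\bar u^{\,G}$, where $G\cap A_u=\emptyset$. It *uses* the coordinates in $G$.

A *route* consists of finitely many steps, possibly none, followed by one jump. For $\mathcal O\subseteq Q_n$ let $b_j(\mathcal O)=\#\{x\in\mathcal O:x^j\notin\mathcal O\}$.

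**Theorem 3.1 (Routing theorem).** *Let $\mathcal O\subseteq Q_n$. One can choose a route from every $x\in\mathcal O$, whose jump starts at a point $\iota(x)$ and ends at a point $\pi(x)$, so that*

1. *$\iota\colon\mathcal O\to Q_n$ is injective;*
2. *$\pi$ is a permutation of $\mathcal O$;*
3. *the routes together use each coordinate $j$ at most $b_j(\mathcal O)$ times.*

If no step leads from $\mathcal O$ to its complement, then $\iota$ is a permutation of $\mathcal O$, and $\pi\circ\iota^{-1}$ has the properties of the bijection in [Tur, Theorem 3.1].

For the proof, let $s_1,\dots,s_n$ be indeterminates, and let $M$ be the matrix indexed by $Q_n$ with entries $M[u,z]=\prod_{i:\,u_i=z_i}s_i$. We take two facts from [Tur, Section 3] and include their proofs.

**Lemma 3.2 (Turturean).**

1. *For $A\subseteq[n]$, the sum $\sum_{S\subseteq A}\prod_{i\in S}(-s_i)\,M[u^S,z]$ equals $\prod_{i\in A}(1-s_i^2)\,M[u,z]$ if $A\subseteq\Delta(u,z)$, and it is $0$ otherwise.*
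2. *The polynomial $\det M[\mathcal O,\mathcal O]$ contains a monomial whose degree in each $s_j$ is at most $b_j(\mathcal O)$.*

*Proof.* (1) The sum factors over the coordinates. The factor of $i\in A$ is $s_i-s_i$ if $u_i=z_i$, and it is $1-s_i^2$ otherwise.

(2) The determinant is not zero, because only the identity permutation contributes the monomial $\prod_js_j^{|\mathcal O|}$. Its degree in each variable is at most $|\mathcal O|$.

The set $\mathcal O$ contains $e_j=(|\mathcal O|-b_j(\mathcal O))/2$ pairs $\{x,x^j\}$. In each pair, subtract $s_j$ times one row from the other. By (1), the new row is divisible by $1-s_j^2$. These polynomials are coprime for distinct $j$, so
$$\det M[\mathcal O,\mathcal O]=R\cdot\prod_j(1-s_j^2)^{e_j}$$
for a non-zero polynomial $R$ of degree at most $b_j(\mathcal O)$ in each $s_j$. The product has constant term $1$. Hence a monomial of least total degree in $R$ also occurs in the determinant. ∎

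*Proof of Theorem 3.1.* Put $N[u,u^S]=-\prod_{i\in S}(-s_i)$ for every step $u\to u^S$, and let the other entries of $N$ be $0$. Let $J=(I-N)M$. By Lemma 3.2(1), the entry $J[u,z]$ vanishes unless $u\to z$ is a jump. If it is a jump, the entry is divisible by the product of the $s_i$ over the coordinates that it uses.

The entries of $N$ have no constant term. So $W=\sum_{r\ge0}N^r$ is defined over the ring of formal power series, and $M=WJ$. The entry $W[x,u]$ is a signed sum of monomials, one for each sequence of steps from $x$ to $u$. The exponent of $s_j$ in such a monomial counts the uses of $j$.

The Cauchy–Binet formula gives
$$\det M[\mathcal O,\mathcal O]=\sum_{\iota}\sum_{\pi}\operatorname{sgn}(\pi)\prod_{x\in\mathcal O}W[x,\iota(x)]\;J[\iota(x),\pi(x)],$$
where $\iota$ ranges over the injections $\mathcal O\to Q_n$ and $\pi$ over the permutations of $\mathcal O$. The monomial of Lemma 3.2(2) occurs in one of these products. It is therefore divisible by the monomial that counts the uses in some system of routes with this $\iota$ and this $\pi$. That system has the three properties. ∎

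## 4. From routes to relative entropy

We apply the routing theorem in all subcubes and to all level sets of a density. For $g\colon Q_n\to\mathbb R$, let $\mu_g$ be the probability measure proportional to $e^g$.

**Theorem 4.1.** *Let $\lambda^x$ be a lower row of $g$ at each $x$, let $\ell\in[0,\infty)^n$, and put $H(x)=\{j:\lambda^x_j>\ell_j\}$. There are jointly distributed random points $v,y,z$ such that $z\sim\mu_g$, such that $\Delta(y,z)\subseteq H(v)$ always, and such that*
$$D\bigl(\operatorname{law}(v,y)\,\big\|\,\mu_g\otimes\mu\bigr)\le\frac12\,\mathbb E_{x\sim\mu_g}\sum_j\ell_j\lambda^x_j .$$

*Proof.* Adding a constant to $g$, we may assume that $p=e^g$ has mean $1$. For $t>0$ put $\mathcal O_t=\{x:p(x)>t\}$. Only finitely many sets occur in this way.

*Step 1: one level.* For every $U\subseteq[n]$ and every subcube with free coordinates $U$, apply Theorem 3.1 inside this subcube. Use its intersection with $\mathcal O_t$ and the sets $A_u=U\setminus H(u)$. The antipode of $u$ in the subcube is $u^U$.

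Every pair $(x,U)$ with $x\in\mathcal O_t$ now has a route. Put
$$v=\iota(x),\qquad y=v^U,\qquad z=\pi(x).$$
By the definition of a jump, $\Delta(y,z)\subseteq H(v)$. The map $(x,U)\mapsto(z,U)$ permutes these pairs. The map $(x,U)\mapsto(v,y)$ is injective, because $(v,y)$ determines the subcube. So its image $\mathcal S_t$ satisfies
$$(\mu\otimes\mu)(\mathcal S_t)=\mu(\mathcal O_t).$$
Each $j$ lies in $2^{n-1}$ sets $U$, so all the routes together use $j$ at most $2^{n-1}b_j(\mathcal O_t)$ times.

*Step 2: a random level.* Draw $x\sim\mu_g$, draw $t$ uniformly from $(0,p(x))$, and draw $U$ uniformly. Given $t$, the pair $(x,U)$ is uniform among the pairs of Step 1. Hence $z\sim\mu_g$. The expected number of uses of $j$ is at most
$$\int_0^\infty\frac{2^{n-1}b_j(\mathcal O_t)}{4^n}\,dt=\frac12\,\mathbb E_\mu\bigl(p(x)-p(x^j)\bigr)^+\le\frac12\,\mathbb E_{\mu_g}\lambda^x_j .$$
Here we used $p(x^j)\ge p(x)e^{-\lambda^x_j}\ge p(x)(1-\lambda^x_j)$.

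A step $u\to u^S$ lowers $g$ by at most $\lambda^u(S)\le\ell(S)$. Therefore
$$\mathbb E\,g(x)-\mathbb E\,g(v)\le\frac12\,\mathbb E_{\mu_g}\sum_j\ell_j\lambda^x_j .\tag{4.1}$$

*Step 3: the entropy.* The law of $(v,y)$ has density $\rho=\int_0^\infty1_{\mathcal S_t}\,dt$ with respect to $\mu\otimes\mu$. The function $1+\log t$ is increasing, so its integral over a subset of $(0,\infty)$ of length $\rho$ is at least $\int_0^\rho(1+\log t)\,dt=\rho\log\rho$. Consequently
$$\mathbb E_{\mu\otimes\mu}[\rho\log\rho]\le\int_0^\infty(1+\log t)\,\mu(\mathcal O_t)\,dt=\mathbb E_\mu[p\log p]=\mathbb E\,g(x).$$
The relative entropy in the theorem equals $\mathbb E_{\mu\otimes\mu}[\rho\log\rho]-\mathbb E\,g(v)$. Now use (4.1). ∎

## 5. The deletion inequality

For $F\colon Q_n\to\mathbb R$, $H\subseteq[n]$ and $\beta>0$ put
$$F_H(y)=\max_{S\subseteq H}F(y^S),\qquad L_\beta(F)=\frac1\beta\log\mathbb E\,e^{\beta F}.$$
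Then $(F_H)_{H'}=F_{H\cup H'}$. A lower row of $F$ at a maximizing point $y^S$ is a lower row of $F_H$ at $y$. Theorem 4.1 needs only lower rows, so we can apply it repeatedly.

**Proposition 5.1.** *Let $m\in[0,\infty)^n$. Suppose that $F$ has at every $x$ a lower row $a^x$ with $\sum_j\sqrt{m_j}\,a^x_j\le B$. Then for every $\beta>0$,*
$$L_\beta(F)\le\max_{H\subseteq[n]}\bigl(\mathbb E\,F_H-m(H)\bigr)+7\sqrt\beta\,B .$$

*Proof.* Apply Theorem 4.1 with $g=\beta F$, $\lambda^x=\beta a^x$ and $\ell_j=\sqrt{\beta m_j}$. Every $j\in H(v)$ satisfies $\sqrt{m_j}<\sqrt\beta\,a^v_j$, so
$$m(H(v))\le\sqrt\beta\,B .$$
By the chain rule, $\mathbb E_vD(\operatorname{law}(y\mid v)\,\|\,\mu)\le\frac12\beta^{3/2}B$.

We have $\mathbb E\,F(z)-L_\beta(F)=D(\mu_g\|\mu)/\beta\ge0$. Using (2.1) for the function $\frac\beta2F_{H(v)}$, conditionally on $v$, we get
$$L_\beta(F)\le\mathbb E\,F(z)\le\mathbb E\,F_{H(v)}(y)\le\mathbb E_v\,L_{\beta/2}(F_{H(v)})+\sqrt\beta\,B .$$
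Hence some set $H$ satisfies
$$L_\beta(F)\le L_{\beta/2}(F_H)-m(H)+2\sqrt\beta\,B .$$

The function $F_H$ again satisfies the hypothesis, and $m$ is subadditive. After $r$ repetitions,
$$L_\beta(F)\le\max_H\bigl(L_{\beta/2^r}(F_H)-m(H)\bigr)+\frac{2\sqrt\beta\,B}{1-2^{-1/2}} .$$
The last term is at most $7\sqrt\beta B$. As $r\to\infty$, we have $L_{\beta/2^r}(F_H)\to\mathbb E\,F_H$ for each of the finitely many sets $H$. ∎

*Proof of Theorem 1.5.* Take $F=-d_\emptyset$. If $x$ attains the minimum in $d_\emptyset(y)$, then $a^x$ is a lower row of $F$ at $y$. Moreover $F_H=-d_H$. Since $F=0$ on $X$, we have $L_\beta(F)\ge-k/\beta$. Proposition 5.1 gives
$$\min_H\bigl(m(H)+\mathbb E\,d_H\bigr)\le\frac k\beta+7\sqrt\beta\,B .$$
The infimum of the right-hand side over $\beta$ is $3(7/2)^{2/3}(kB^2)^{1/3}\le7(kB^2)^{1/3}$. ∎

We record a concentration bound for Section 8. For $0$-rows it is, up to constants, a case of [BLS, Theorem 1.1].

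**Lemma 5.2.** *Let $\varepsilon>0$, and let $f$ have at every $x\in Q_n$ an $\varepsilon$-row $a^x$ of cost at most $K$. If $\mathbb E\,a^x_j\le\tau$ for all $j$, then*
$$\Pr\bigl[|f-\mathbb Ef|\ge3\varepsilon\bigr]\le2\exp\Bigl(-\frac{\varepsilon^3}{343K^2\tau}\Bigr).$$

*Proof.* Suppose that $X=\{f\ge\mathbb Ef+3\varepsilon\}$ has measure $e^{-k}>0$. Apply Theorem 1.5 with $m_j=\mathbb E\,a^x_j$ and $B=K\sqrt\tau$.

Given $y$, let $x$ attain the minimum in $d_H(y)$. Compare both $x$ and $y$ with the point that agrees with $x$ on $H$ and with $y$ elsewhere. This gives
$$\mathbb Ef+3\varepsilon-f(y)\le2\varepsilon+d_H(y)+a^y(H).$$
Averaging over $y$ yields $\varepsilon\le7(kK^2\tau)^{1/3}$. The lower tail follows by considering $-f$. ∎

## 6. The flatness inequality

An arbitrary family of weights can have small means and still be concentrated on a single coordinate at every input. We show that a stable family cannot behave in this way.

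**Theorem 6.1 (Flatness inequality).** *Let $w$ be $\kappa$-stable. Put*
$$m_j=\mathbb E\,w^x_j,\qquad V=\sum_jm_j^{3/2},\qquad\Phi(\eta)=\mathbb E\sum_jw^x_j\,1_{\{w^x_j>\eta\}} .$$
*Then for every $\eta>0$,*
$$\Phi(\eta)\le C\bigl(\kappa V^{2/3}+\kappa^{3/2}V\eta^{-1/2}\bigr).$$

*Proof.* *Step 1: marking the heavy coordinates.* Let $\Lambda(x)=\{j:w^x_j>\eta\}$. In the cube $Q_n\times Q_n$, let $X$ be the set of pairs $(x,x')$ such that
$$\sum_j\sqrt{m_j}\,w^x_j\le4V,\qquad|\Lambda(x)|\le\frac{4\Phi(\eta)}\eta,\qquad x'_j=1\ \text{ for all }j\in\Lambda(x).$$
By Markov's inequality, each of the first two conditions fails with probability at most $\frac14$. So $X$ has measure at least $\frac12\cdot2^{-4\Phi(\eta)/\eta}\ge e^{-k}$, where $k=1+3\Phi(\eta)/\eta$.

Give both copies of the coordinate $j$ the price $m_j$, and give both the weight $w^x_j$ at $(x,x')$. Theorem 1.5 applies with $B=8V$. It gives a set $H$, with parts $H_1$ and $H_2$ in the two copies of $[n]$, such that
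$$m(H_1)+m(H_2)+\mathbb E\,d_H\le28\,V^{2/3}k^{1/3}.\tag{6.1}$$

*Step 2: a pointwise bound.* Fix $(y,y')$, and let $(x,x')\in X$ attain the minimum in $d_H(y,y')$. Then $d_H(y,y')=d_1+d_2$, where
$$d_1=w^x(\Delta(x,y)\setminus H_1),\qquad d_2=w^x(\Delta(x',y')\setminus H_2).$$
Let $z$ agree with $x$ on $H_1$ and with $y$ elsewhere. Stability for the pairs $(x,z)$ and $(y,z)$ gives
$$\sum_j\Bigl(\sqrt{w^x_j}-\sqrt{w^y_j}\Bigr)^2\le2\kappa\bigl(d_1+w^y(H_1)\bigr).$$

Let $E=\{j:w^y_j>4\eta,\ y'_j=-1\}$, and let $j\in E$. If $w^x_j\le w^y_j/4$, then $w^y_j\le4\bigl(\sqrt{w^x_j}-\sqrt{w^y_j}\bigr)^2$. Otherwise $j\in\Lambda(x)$, so $x'_j\ne y'_j$. In that case either $j\in H_2$, or $j$ contributes $w^x_j>w^y_j/4$ to $d_2$. Altogether,
$$w^y(E)\le8\kappa\bigl(d_1+w^y(H_1)\bigr)+4d_2+w^y(H_2).$$

*Step 3: a recursion.* For uniform $(y,y')$, the mean of $w^y(E)$ is $\Phi(4\eta)/2$. Put $A=448\kappa V^{2/3}$. By Step 2 and (6.1),
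$$\Phi(4\eta)\le A\,k^{1/3}\le A+A\Bigl(\frac{3\Phi(\eta)}\eta\Bigr)^{1/3}\le A+\frac14\Phi(\eta)+\frac43A^{3/2}\eta^{-1/2}.$$
The last inequality is $u^{1/3}v^{2/3}\le\frac13u+\frac23v$ with $u=\frac34\Phi(\eta)$ and $v=2A^{3/2}\eta^{-1/2}$.

Apply this bound at $\eta/4,\eta/16,\dots$. Since $\Phi$ is bounded, we obtain
$$\Phi(\eta)\le\sum_{i\ge0}4^{-i}\Bigl(A+\frac43\,2^{i+1}A^{3/2}\eta^{-1/2}\Bigr)=\frac43A+\frac{16}3A^{3/2}\eta^{-1/2}.\qquad∎$$

## 7. Summing over the scales and the proof of the main theorem

We shall apply the flatness inequality at infinitely many scales. The next lemma makes the resulting errors summable.

**Lemma 7.1.** *Let $(Z_l)_{l\ge1}$ be a non-negative martingale with mean $m$, and let $s_{l+1}=s_l/2>0$. Then*
$$\sum_l s_l^{-1/2}\,\mathbb E\bigl[Z_l^{3/2}1_{\{Z_l\le s_l\}}\bigr]\le6m .$$

*Proof.* Let $\varphi(r)=r^{3/2}$ for $0\le r\le1$ and $\varphi(r)=\frac32r-\frac12$ for $r\ge1$. This function is convex, it satisfies $0\le\varphi(r)\le\frac32r$, and
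$$\tfrac12\varphi(2r)-\varphi(r)\ge\tfrac14r^{3/2}1_{\{r\le1\}} .$$
Indeed, the left-hand side is $(\sqrt2-1)r^{3/2}$ for $r\le\frac12$ and $\frac14$ for $r\ge1$. On $[\frac12,1]$ the difference of the two sides is concave and is non-negative at both ends.

Put $G_l=s_l\,\mathbb E\,\varphi(Z_l/s_l)$, so that $0\le G_l\le\frac32m$. By Jensen's inequality, $G_{l+1}\ge\frac12s_l\,\mathbb E\,\varphi(2Z_l/s_l)$. Hence the $l$th term of the sum is at most $4(G_{l+1}-G_l)$. ∎

**Theorem 7.2 (Coupling).** *Let $w$ be $\kappa$-stable with $w^x([n])\le T$ for all $x$, and let $\nu$ be $\delta$-dense. There is a coupling of $x\sim\nu$ and $y\sim\mu$ with*
$$\mathbb E\,w^y(\Delta(x,y))\le C\,T\,\kappa^{3/4}\delta^{1/8}.$$

*Proof.* *Step 1: the coupling.* We generate $x$ and $y$ one coordinate at a time. Let $\mathcal F_i$ be the history after $i$ rounds.

In round $i$, average the weights over all points that agree with the known part of $y$. Let $j_i$ be an unrevealed coordinate with the largest average, and let $\tau_i$ be that average. Draw $x_{j_i}$ from $\nu$ conditioned on the known part of $x$, and draw $y_{j_i}$ uniformly. Couple these two bits optimally, and let $p_i$ be the conditional probability that they differ.

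Then $x\sim\nu$. Given $\mathcal F_i$, the unrevealed part of $y$ is uniform. In particular,
$$\mathbb E\sum_i\tau_i=\mathbb E\sum_iw^y_{j_i}\le T .$$
Put $\tau_i^*=\min_{i'\le i}\tau_{i'}$ and $\sigma(s)=\#\{i:\tau^*_i>s\}$. The event $i\le\sigma(s)$ is determined by $\mathcal F_{i-1}$, so $\sigma(s)$ is a stopping time. At that time every unrevealed coordinate has conditional mean weight at most $s$.

For any $R>0$,
$$w^y(\Delta(x,y))\le2R\sum_i\tau^*_i\,1_{\{x_{j_i}\ne y_{j_i}\}}+\sum_iw^y_{j_i}\,1_{\{w^y_{j_i}>2R\tau^*_i\}} .\tag{7.1}$$

*Step 2: the first sum.* Let $\Gamma_i$ be the cell defined by the first $i$ revealed bits of $x$, and put $h_i=\log(\nu(\Gamma_i)/\mu(\Gamma_i))$. Density gives $h_i\le\delta i$. Pinsker's inequality gives $\mathbb E[h_i-h_{i-1}\mid\mathcal F_{i-1}]\ge2p_i^2$. Therefore $\mathbb E\sum_{i\le\sigma(s)}p_i^2\le\delta\,\mathbb E\,\sigma(s)$, and by the Cauchy–Schwarz inequality
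$$\mathbb E\sum_{i\le\sigma(s)}p_i\le\sqrt\delta\;\mathbb E\,\sigma(s).$$
Integrating over $s>0$, we get
$$\mathbb E\sum_i\tau^*_ip_i\le\sqrt\delta\;\mathbb E\sum_i\tau^*_i\le\sqrt\delta\,T .$$

*Step 3: the second sum.* For $l\ge1$ let $s_l=2^{-l}T/R$, and let $U_l$ be the set of coordinates that are unrevealed at time $\sigma(s_l)$.

Suppose that $w^y_{j_i}>2R\tau^*_i$, and choose $l$ with $Rs_l<w^y_{j_i}\le2Rs_l$. Then $\tau^*_i<s_l$, so $j_i\in U_l$. The second sum in (7.1) is therefore at most
$$\sum_{l\ge1}\sum_{j\in U_l}w^y_j\,1_{\{w^y_j>Rs_l\}} .$$

Put $Z_{l,j}=\mathbb E[w^y_j\mid\mathcal F_{\sigma(s_l)}]$ and $V_l=\sum_{j\in U_l}Z_{l,j}^{3/2}$. Apply Theorem 6.1 in the cell defined by the part of $y$ known at time $\sigma(s_l)$. It shows that the $l$th inner sum has conditional mean at most
$$C\bigl(\kappa V_l^{2/3}+\kappa^{3/2}V_l\,(Rs_l)^{-1/2}\bigr).$$

For $j\in U_l$ we have $Z_{l,j}\le s_l$. This gives $V_l\le T\sqrt{s_l}$, and so $\sum_lV_l^{2/3}\le CTR^{-1/3}$. For each $j$ the sequence $(Z_{l,j})_l$ is a martingale, and the means of these martingales add up to at most $T$. By Lemma 7.1, $\sum_ls_l^{-1/2}\,\mathbb E\,V_l\le6T$.

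*Step 4: conclusion.* We have shown that
$$\mathbb E\,w^y(\Delta(x,y))\le CT\bigl(R\sqrt\delta+\kappa R^{-1/3}+\kappa^{3/2}R^{-1/2}\bigr).$$
Take $R=\kappa^{3/4}\delta^{-3/8}$ and put $\theta=\kappa^{3/4}\delta^{1/8}$. The bracket equals $2\theta+\theta^{3/2}$, which proves the theorem when $\theta\le1$. When $\theta>1$, the trivial bound $T$ suffices. ∎

*Proof of Theorem 1.1.* By Lemma 2.3, Theorem 7.2 applies to the query weights with $\kappa=4T^2$. By (2.2), with $x$ and $y$ exchanged,
$$\mathbb E\,\|\psi_{T+1}(x)-\psi_{T+1}(y)\|^2\le C\,T^{7/2}\delta^{1/8}.$$
The advantage is at most the square root of the left-hand side. ∎

*Proof of Corollary 1.2.* We may assume that $\delta\le\frac12$. Let $b=\lceil\log_2(q/\delta)\rceil$. Replace each symbol, independently, by a uniformly random $b$-bit integer congruent to it modulo $q$. There are at least $(1-\delta)2^b/q$ choices for this integer.

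The probability of any event that depends on $r$ of these blocks is at most $(q^\delta/(1-\delta))^r$ times its uniform probability. So the resulting distribution on bits is $3\delta\log_2q$-dense. (If this parameter exceeds $1$, the claim is trivial.) The same is true if we start from the uniform distribution on $[q]^n$.

A query to a symbol costs at most $2b$ queries to bits. Two applications of Theorem 1.1 bound the advantage by $C(Tb)^{7/4}(\delta\log q)^{1/16}$, which is at most $C(T\log q)^2\delta^{1/17}$. ∎

*Proof of Corollary 1.6.* We use the decomposition of [GLMWZ, CDGS]. Put $\delta=(S+\log_2(1/\gamma))/P$. We may assume that $\delta\le1$.

Start with $X=Z^{-1}(z)$. While $\mu(X)\ge\gamma2^{-S}$, choose a cell $\Gamma$ of largest codimension such that $\mu(X\cap\Gamma)\ge\mu(X)\mu(\Gamma)^{1-\delta}$, and remove the part $X\cap\Gamma$ from $X$. Such a cell exists, because $Q_n$ qualifies. By maximality, the uniform distribution on the removed part is $\delta$-dense on the free coordinates of $\Gamma$. Also $\mu(\Gamma)^\delta\ge\gamma2^{-S}$, so $\Gamma$ has codimension at most $P$.

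To define $Y_z$, replace the uniform distribution on each part by the uniform distribution on its cell, and replace the remainder by $\mu$. The remainders for all $z$ have total measure at most $\gamma$. Apply Theorem 1.1 to each part. ∎

## 8. Polynomials and permutations

We prove Theorems 1.3 and 1.4 together. Let $\Omega$ be either $Q_n$ or a product of symmetric groups. In the second case we regard an element of $\Omega$ as a permutation $x$ of $[n]$ that preserves given blocks, and we write $x_i=x(i)$.

An *entry* of $x$ is a pair $(i,x_i)$. A classical query asks for $x_i$ or, in the case of permutations, possibly for $x^{-1}(j)$. Either kind reveals one entry. Put $\Xi=1$ for the cube and $\Xi=(\log_2n)^{10}$ for permutations.

Throughout this section, $f\colon\Omega\to[0,1]$ has at every $x$ an $\varepsilon$-row $a^x$ of cost at most $K$, where $0<\varepsilon\le K$. We call $a^x_i$ the weight of the entry $(i,x_i)$. A cell is *$\tau$-regular* if every query that reveals an unprescribed entry reveals, on average over the cell, weight at most $\tau$.

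**Lemma 8.1.** *Let $\tau\ge K/n$, and let $\Gamma$ be a $\tau$-regular cell. There is a number $e(\Gamma)\in[0,1]$ with*
$$\Pr_{x\in\Gamma}\bigl[|f(x)-e(\Gamma)|\ge3\varepsilon\bigr]\le4\exp\Bigl(-\frac{c\,\varepsilon^3}{\Xi K^2\tau}\Bigr).$$

*Proof.* For the cube this is Lemma 5.2. For permutations, relabel the unprescribed positions and values, so that $\Gamma$ becomes a product $G$ of symmetric groups on at most $n$ points in total.

*Step 1: generating $G$ from coins.* A round of the Thorp shuffle pairs the cards by position, and one fair coin per pair decides their order. Morris [Mor] proved that the total variation mixing time for any even number $r$ of cards is $O(\log^4r)$.

Shuffle each factor of $G$ for $O(\log^5n)$ rounds. If a factor has odd size, add a dummy card, and at the end move the card in the extra position to the position of the dummy. This gives a map $\xi\mapsto\pi_\xi\in G$, defined on a cube of coins, whose law is within $\theta=1/(4n)$ of uniform in total variation.

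Let $C_i(\xi)$ be the set of coins met by the card $i$, together with those met by the dummy if $i$ takes its place. These coins determine $\pi_\xi(i)$. Each set $C_i(\xi)$ has size at most $b=O(\log^5n)$, and each coin belongs to at most two of these sets.

*Step 2: transferring the rows.* Let $x=\pi_{\xi'}^{-1}\pi_\xi$, with independent $\xi$ and $\xi'$. An entry $(i,j)$ of $x$ survives any change of the coins outside $C_i(\xi)$ and $C_j(\xi')$. Give each coin the total weight of the entries $(i,j)$ for which it belongs to one of these two sets. This defines $\varepsilon$-rows of the function $(\xi,\xi')\mapsto f(x)$, of cost at most $2bK$.

Consider a coin of $\xi$. Given $\xi$, it belongs to at most two fixed positions $i$, and $x$ is within $\theta$ of uniform. By regularity for forward queries, its mean weight is at most $2\tau+\theta K\le3\tau$. For a coin of $\xi'$, condition on $\xi'$ and use regularity for inverse queries. Lemma 5.2 now gives the required bound, with $2$ in place of $4$, for this distribution of $x$.

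*Step 3: the uniform distribution.* Let $u=1/|G|$, and write $\min(\Pr[\pi_\xi=h],u)=u(1-e_h)$. Then $u\sum_he_h\le\theta$. For every $g\in G$,
$$\Pr[x=g]\ge u^2\sum_h(1-e_h)(1-e_{hg})\ge u(1-2\theta)\ge\frac u2 .$$
So passing to the uniform distribution at most doubles the probability of any event. ∎

Querying $x$ until a regular cell is reached would cost a second factor $\log(1/\gamma)$, because of the tail of the running time. We choose a regular cell in advance, and we charge its disagreements with $x$ to the row at $x$. This charging resembles the classical bound for decision tree depth in terms of certificate sizes.

**Proposition 8.2.** *There is a number $\Theta$ with $1\le\Theta\le C\,\Xi\,(K/\varepsilon)^4$ such that, for every $k\ge1$, some decision tree of depth at most $\Theta k$, with values in $[0,1]$, approximates $f$ to within $5\varepsilon$ outside a set of measure $16e^{-k}$.*

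*Proof.* Let $\tau=c\,\varepsilon^3/(\Xi K^2k)$, with the constant $c$ of Lemma 8.1. If $\tau<K/n$, read the whole input, which takes fewer than $K/\tau$ queries. Assume from now on that $\tau\ge K/n$.

Every cell $\Gamma$ has a $\tau$-regular subcell $\Gamma'$ with at most $K/\tau$ additional prescribed entries. To see this, take a uniform input in $\Gamma$, and keep making queries that reveal a new entry of conditional mean weight greater than $\tau$. The total weight revealed is at most $K$. So the expected number of queries is at most $K/\tau$, and some run is at most this long.

The tree works in $L=4\lceil K/\varepsilon\rceil$ phases. At the start of a phase, let $\Gamma$ be the cell defined by the answers so far, and choose $\Gamma'$ as above. Record $e(\Gamma')$. For each additional entry $(i,j)$ of $\Gamma'$, query $x_i$, and in the case of permutations also $x^{-1}(j)$. Let $J$ be the set of positions of the entries revealed in this phase. After the last phase, output a median of the recorded numbers. The depth is at most $2LK/\tau$.

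To analyze a phase, define $x'\in\Gamma'$ by forcing the additional entries into $x$ one at a time. On the cube, overwrite $x_i$ by $j$. For permutations, exchange the current value at position $i$ with the value $j$. Then $\Delta(x,x')\subseteq J$. Given the earlier phases, $x$ is uniform on $\Gamma$, and so $x'$ is uniform on $\Gamma'$.

Call the phase *bad* if $|f(x')-e(\Gamma')|\ge3\varepsilon$. By Lemma 8.1 this has probability at most $4e^{-k}$. If the phase is not bad, then
$$|f(x)-e(\Gamma')|\le4\varepsilon+a^x(J).$$
The sets $J$ of different phases are disjoint, so $a^x(J)>\varepsilon$ in fewer than $L/4$ phases. By Markov's inequality, fewer than $L/4$ phases are bad, except with probability $16e^{-k}$. In that case more than half of the recorded numbers are within $5\varepsilon$ of $f(x)$. ∎

**Proposition 8.3.** *Suppose that $\nu(\Gamma)\le e^{\alpha r}\mu(\Gamma)$ for every cell $\Gamma$ of codimension $r$, where $\alpha>0$. Then*
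$$|\mathbb E_\nu f-\mathbb E_\mu f|\le C\bigl(\varepsilon\log n+\sqrt{\alpha\Theta}\bigr).$$

*Proof.* We may assume that $\alpha\Theta\le\frac16$. Put $k_l=2^l(\alpha\Theta)^{-1/2}$ for $l\ge0$, and let $f_l$ be the tree of Proposition 8.2 for $k=k_l$. Let $l^*$ be the first index with $\Theta k_{l^*}\ge n$. Then $l^*\le C\log n$, and we can take $f_{l^*}=f$.

The event $|f_l-f_{l+1}|>10\varepsilon$ has uniform probability at most $32e^{-k_l}$. It is decided by a tree of depth $3\Theta k_l$. So its probability under $\nu$ is at most $32e^{3\alpha\Theta k_l-k_l}\le32e^{-k_l/2}$. Summing over $l<l^*$, we get
$$|\mathbb E_\nu f-\mathbb E_\nu f_0|\le10\,\varepsilon\,l^*+C/k_0 .$$
The same bound holds for $\mu$. Finally, $f_0$ has depth at most $\Theta k_0$, so
$$|\mathbb E_\nu f_0-\mathbb E_\mu f_0|\le e^{\alpha\Theta k_0}-1\le C\sqrt{\alpha\Theta}.\qquad∎$$

*Proof of Theorem 1.4.* Take $K=10d^2$. The first part is Proposition 8.2, with $\varepsilon/5$ in place of $\varepsilon$ and $k=\log(16/\gamma)$. For the second part, apply Proposition 8.3 with $\alpha=\delta$ and $\varepsilon=(K^2\sqrt\delta/\log n)^{1/3}$. ∎

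*Proof of Theorem 1.3.* Let $f$ be the acceptance probability. Let $w^x_i$ be the total query weight, on the input $x$, of the forward query at $i$ and the inverse query at $x_i$. These weights sum to at most $T$.

A query has different answers on $x$ and $y$ only if the entry that it reveals on $x$ has its position in $\Delta(x,y)$. The hybrid argument therefore gives
$$|f(x)-f(y)|\le2\sqrt{T\,w^x(\Delta(x,y))}\le\varepsilon+\frac T\varepsilon\,w^x(\Delta(x,y)).$$
So $f$ has $\varepsilon$-rows of cost at most $K=T^2/\varepsilon$.

A cell of codimension $r$ has measure at least $n^{-r}$, so Proposition 8.3 applies with $\alpha=\delta\log n$. For $\varepsilon\le1$ it bounds the advantage by
$$C\bigl(\varepsilon\log n+\sqrt\delta\,T^4\varepsilon^{-4}\log^{11/2}n\bigr).$$
Take $\varepsilon=T^{4/5}\delta^{1/10}\log n$. If this number exceeds $1$, the theorem is trivial. ∎

## 9. Remarks and open questions

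*The failure probability.* Let $f(x)=\frac12+\frac1{2n}\sum_ix_i$. At every leaf of a tree of depth at most $n/2$, the values of $f$ vary by at least $\frac12$. So the tree errs by more than $\frac15$ on some input. With $\gamma=2^{-n-1}$, this shows that the depth in Theorem 1.4 must grow linearly in $\log(1/\gamma)$, already for $d=1$.

*The exponents.* Theorem 1.1 gives small advantage when $\delta\ll T^{-28}$. The exponent $28$ cannot be lowered below $2$. Indeed, take $2^b$ blocks of $b$ bits, and condition on no block consisting entirely of ones. This distribution is $O(2^{-b})$-dense, and Grover search has constant advantage against it with $O(b\,2^{b/2})$ queries. We do not know the best exponent.

*The logarithms.* We do not know whether the factors $\log n$ in Theorems 1.3 and 1.4 can be removed. Our proof of the dimension-free bound uses the stability of query weights, and we have no substitute for it for general bounded polynomials.

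*Quantum advice.* Corollary 1.6 concerns classical advice. It would be interesting to find a comparable description of an oracle together with a quantum state that depends on it.
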